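\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\eb{\varepsilon}
\def\Dt{\partial_t}
\def\divv{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\F{\mathcal F}
\def\K{\mathcal K}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Charney's conjecture for 3D convection]
{Charney's conjecture for three-dimensional Rayleigh--B\'enard convection in a box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the 3D Rayleigh--B\'enard problem in a rectangular box with rigid walls and insulated sides, we prove that the temperature in an arbitrarily small subdomain determines a Leray--Hopf solution, and that finitely many thermometers determine every uniformly regular solution exponentially fast. The Rayleigh number, the Prandtl number and the rotation rate are arbitrary.
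\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s0}
The long-time behaviour of a dissipative PDE can often be read from finitely many scalar measurements. Functionals $F_1,\dots,F_N$ on the phase space are called \emph{determining} if two solutions must approach each other as $t\to\infty$ whenever the values of these functionals on them do so. The first examples were the low Fourier modes of the 2D Navier--Stokes equations \cite{FP,Lad}. They were followed by nodal values \cite{FT84} and by general classes of functionals \cite{CJT,Chu}. Such systems now underlie much of the theory of continuous data assimilation, see \cite{AOT}.

In practice, some physical fields are much easier to measure than others. In 1969, Charney, Halem and Jastrow \cite{CHJ} suggested, on the basis of numerical experiments, that the history of the \emph{temperature alone} determines the other variables of the atmosphere, including the wind; see also \cite{GSY}. This assertion is known as Charney's conjecture. The Rayleigh--B\'enard problem has become its standard test case, see \cite{ACB,Alt,FJJT,Fos}.

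The rigorous results that we have found in the literature concern models in which the inertia of the fluid is absent or weak, so that the velocity is slaved to the temperature. Farhat, Lunasin and Titi proved the conjecture for convection in a porous medium \cite{FLT1} and for the planetary geostrophic model \cite{FLT2}. For the 3D Boussinesq equations in a horizontally periodic layer, Farhat, Glatt-Holtz, Martinez, McQuarrie and Whitehead \cite{FGM} proved it when the Prandtl number is infinite, or large in comparison with the Rayleigh number. The known algorithms which provably work for all Prandtl numbers use measurements of the velocity, see e.g.\ \cite{FJT}.

When inertia matters, the evidence has been mixed. Nudging with temperature data may fail to recover the velocity \cite{Alt,Fos}, and it was suggested in \cite{FLT2} that such data may be insufficient already for a 2D B\'enard problem. On the other hand, the recent computations \cite{Fos} recover 2D turbulent convection from the temperature by an ensemble Kalman filter. The source of the difficulty is easy to see. If two flows have the same temperature $T$, the difference $w$ of their velocities solves a homogeneous linearized Navier--Stokes system, which may be strongly unstable. The only further information is that $w$ is tangent to the isothermal surfaces. In three dimensions, this leaves a free stream function on every such surface.

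Our starting point is the paper of Ilyin, Kalantarov, Kostianko and Zelik \cite{IKKZ} on functionals of the \emph{pressure} for the 2D Navier--Stokes equations. They make no attempt to show that the difference of two flows with the same pressure decays. Instead, they restrict its equations to the no-slip wall and obtain a closed ODE there, which says that the boundary vorticity is constant along the wall. One more measurement, or a corner of the domain, forces this constant to vanish, and a Carleman estimate completes the proof.

We use this idea to prove Charney's conjecture for the 3D Boussinesq system
\begin{equation}\label{0.B}
\begin{cases}
\Dt u+(u,\nabla)u+f\,e_3\times u+\nabla p=\nu\Delta u+b\,Te_3,\qquad \divv u=0,\\
\Dt T+(u,\nabla)T=\kappa\Delta T
\end{cases}
\end{equation}
in the convection cell $\Omega=(0,L_1)\times(0,L_2)\times(0,1)\ni(x,y,z)$ with rigid walls, isothermal plates and insulated sides:
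\begin{equation}\label{0.bc}
u\big|_{\partial\Omega}=0,\quad T\big|_{z=0}=1,\quad T\big|_{z=1}=0,\quad
\partial_nT=0\ \text{ on the side walls}.
\end{equation}
The constants $\nu,\kappa,L_1,L_2>0$ and $b,f\in\R$ are arbitrary, and so are the Rayleigh number $b/(\nu\kappa)$ and the Prandtl number $\nu/\kappa$. No genericity is assumed. We consider solutions whose temperature lies between the temperatures of the plates. For every non-empty open set $\omega\subset\Omega$, we show the following, see Theorem \ref{Th.main}.
\begin{enumerate}
\item Two Leray--Hopf solutions which have the same temperature in $\omega$ during a time interval coincide in the whole of $\Omega$ on this interval.
\item If the temperatures of two Leray--Hopf solutions approach each other in $\omega$ as $t\to\infty$, then so do the solutions, in the mean over unit time intervals. Finitely many thermometers in $\omega$ give any prescribed accuracy.
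\item If one of the two solutions stays bounded in $H^1$, then finitely many thermometers in $\omega$ are determining. Moreover, a Lipschitz stability estimate holds with any prescribed exponential rate.
\end{enumerate}
The first two statements need no hypothesis on the regularity of 3D flows. We do not prove that nudging converges, and we do not estimate the number of thermometers. The proof uses the corners of the box, and the first statement is false in a circular cylinder.

The new step takes place on a \emph{side} wall. There, the condition $(w,\nabla)T=0$ turns the ODE of \cite{IKKZ} into a closed second order \emph{hyperbolic} equation for the shear stress of $w$, in which time is only a parameter. Its characteristics are the isotherms and their orthogonal trajectories. By \eqref{0.bc}, the bottom edge of the wall belongs to the first family and a vertical edge belongs to the second. The shear stress vanishes on both edges, so it solves a Goursat problem with zero data. For the Stokes system linearized at the rest state $T=1-z$, our uniqueness question concerns flows with one vanishing component, which were studied in cylinders by Lions and Zuazua \cite{LZ}. Corners were also used for unique continuation in the 2D Stokes system by Osses and Puel \cite{OP}.

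The text is arranged in the following way. In \S\ref{s1}, we recall the theory of weak solutions of \eqref{0.B} and establish the regularity up to the edges of the box which we need.

In \S\ref{s2}, we introduce the admissible temperature functionals and reduce the stability estimates to a uniqueness statement for a linear system, which we call the separation property.

In \S\ref{s3}, we formulate the main theorem, verify the separation property and deduce the theorem from it.

The limits of the method and some open problems are discussed in \S\ref{s4}.

\section[Preliminaries I. 3D Boussinesq equations]{Preliminaries I. 3D Boussinesq equations:\\ weak solutions, regularity and analyticity}\label{s1}
This section collects the properties of solutions which are used later. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the inner product in $L^2(\Omega)$, and $u=(u^x,u^y,u^z)$ for the components of a vector field. We begin with the stationary Stokes problem.

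\begin{theorem}\label{Th.St}
Let $\Omega\subset\R^3$ be a bounded convex polyhedron, and let $(v,p)\in H^1_0\times L^2$, where $p$ has zero mean, solve $-\Delta v+\nabla p=F$, $\divv v=0$. Then
\begin{equation}\label{1.St}
\|v\|_{H^2}+\|p\|_{H^1}\le C\|F\|_{L^2},\qquad
\|v\|_{C^{1,\sigma}(\bar\Omega)}+\|p\|_{C^{\sigma}(\bar\Omega)}\le C\|F\|_{L^6},
\end{equation}
where $C$ and $\sigma\in(0,1/2]$ depend only on $\Omega$.
\end{theorem}
The first estimate is due to Dauge \cite{Dau}. The second is due to Maz'ya and Rossmann \cite{MR}, see also \cite{GNS}.

For the temperature, we set $\theta:=T-(1-z)$ and use \emph{reflection}: we extend $\theta$ oddly across the plates and evenly across the side walls. The Poisson equation for $\theta$ then becomes a periodic one, so the usual $W^{2,p}$-estimates hold for it.

Let $H$ be the $L^2$-space of pairs $U=(u,\theta)$ with $\divv u=0$ and $u\cdot n|_{\partial\Omega}=0$. Let $V\subset H$ consist of the $H^1$-pairs with $u|_{\partial\Omega}=0$ and $\theta|_{z=0,1}=0$, with the norm $\|U\|_V^2=\nu\|\nabla u\|^2+\kappa\|\nabla\theta\|^2$. We denote by $A$ the self-adjoint operator in $H$ generated by this quadratic form. By the above, $D(A)\subset H^2(\Omega)$. Problem \eqref{0.B}, \eqref{0.bc} takes the form
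\begin{equation}\label{1.eq}
\Dt U+AU+B(U,U)+RU=0,
\end{equation}
where $\Pi$ is the Leray projector and
$$
B(U,\tilde U)=\big(\Pi(u,\nabla)\tilde u,\,(u,\nabla)\tilde\theta\big),\qquad
RU=\big(\Pi(f e_3\times u-b\theta e_3),\,-u^z\big).
$$
The operator $R$ is bounded in $H$, and
\begin{equation}\label{1.Best}
(B(U,\tilde U),\tilde U)=0,\qquad
\|B(U,\tilde U)\|\le C\|U\|_V\|\tilde U\|_V^{1/2}\|A\tilde U\|^{1/2}.
\end{equation}

\begin{definition}\label{Def.weak}
A \emph{weak} (Leray--Hopf) solution on an open interval $J$ is a weakly continuous function $U:J\to H$, $U\in L^2_{loc}(J,V)$, which solves \eqref{1.eq} in the sense of distributions, satisfies $0\le T\le1$, and obeys
\begin{equation}\label{1.en}
\frac12\|U(t)\|^2+\int_s^t\big(\|U\|_V^2+(RU,U)\big)\,dt'\le\frac12\|U(s)\|^2
\end{equation}
for almost all $s\in J$ and all $t\in J$, $t>s$. It is \emph{strong} on an open interval $I$ if $U\in C(I,V)\cap L^2_{loc}(I,D(A))$. We denote by $E(U)$ the open set of times near which $U$ is strong, and by $\K_\rho$ the set of weak solutions on $(0,\infty)$ with $\sup_t\|U(t)\|\le\rho$.
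\end{definition}

The condition $0\le T\le1$ is the usual maximum principle for the B\'enard problem, see \cite{FMT}. Every initial state in $H$ which satisfies it gives rise to at least one global weak solution.

\begin{theorem}\label{Th.weak}
The weak solutions have the following properties.

{\rm a)} There is $\rho_0$ such that every weak solution on $(0,\infty)$ satisfies $\|U(t)\|\le\rho_0$ for all large $t$. If $U\in\K_\rho$, then $\int_t^{t+1}\|U\|_V^2\,dt'\le C_\rho$ for all $t>0$.

{\rm b)} The set $E(U)$ has full measure in $J$.

{\rm c)} For every $M$, there are $\tau=\tau(M)\in(0,1/2]$ and $C_M$ with the following property. If $U$ is a weak solution on $(0,\infty)$, $s\in E(U)$ and $\|U(s)\|_V\le M$, then $[s,s+2\tau]\subset E(U)$ and
$$
\sup_{[s,s+2\tau]}\|U\|_V^2+\int_s^{s+2\tau}\|AU\|^2\,dt\le C_M.
$$

{\rm d)} Let $U_1,U_2$ be weak solutions on $(0,\infty)$ and $\sup_t\|U_1(t)\|_V\le M$. Then $U_1$ is strong and, for some $K=K(M)\ge0$,
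\begin{equation}\label{1.ws}
\|U_1(t)-U_2(t)\|\le e^{K(t-s)}\|U_1(s)-U_2(s)\|,\qquad s\in E(U_2),\ \ t\ge s.
\end{equation}
\end{theorem}
These are the classical dissipative estimate, Leray's structure theorem, local strong solvability and weak--strong stability. Their proofs for the Navier--Stokes equations, see \cite{CF,RRS}, use only \eqref{1.Best}, \eqref{1.en} and the Sobolev inequalities, and apply to \eqref{1.eq}. For a), one uses in addition that $|\theta|\le1$, whence $|(RU,U)|=|(1+b)(\theta,u^z)|\le C\|u\|$.

The difference $\xi=(w,\vartheta)$ of two solutions $U_1$ and $U_2$ satisfies
\begin{equation}\label{1.lin}
\Dt\xi+A\xi+B(U_2,\xi)+B(\xi,U_1)+R\xi=0.
\end{equation}
In components, with a pressure $\pi$, this reads
\begin{equation}\label{1.linc}
\begin{cases}
\Dt w+(u_2,\nabla)w+(w,\nabla)u_1+fe_3\times w+\nabla\pi=\nu\Delta w+b\vartheta e_3,\\
\Dt\vartheta+(u_2,\nabla)\vartheta+(w,\nabla)T_1=\kappa\Delta\vartheta,\qquad\divv w=0.
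\end{cases}
\end{equation}
We regard \eqref{1.lin} as a linear equation and consider all of its solutions, not only $U_1-U_2$. For $U_1=U_2$, it is the equation in variations.

\begin{proposition}\label{Prop.reg}
Let $U_1,U_2$ be strong solutions on an open interval $J$, let $\xi\in C(J,V)\cap L^2_{loc}(J,D(A))$ solve \eqref{1.lin}, and set $Z=(U_1,U_2,\xi)$. Then:

{\rm a)} $Z$ is analytic in $t\in J$ with values in $D(A)^3$ and in $C^{1,\sigma}(\bar\Omega)$. The pressure $\pi$, normalized to vanish at the vertex $(0,0,0)$, is analytic with values in $C^\sigma(\bar\Omega)$. On a compact set $J'\subset J$, the $D(A)$-norms of $Z$ and $\Dt Z$ are bounded in terms of $\sup_J\|Z\|_V$ and the distance from $J'$ to $\partial J$.

{\rm b)} $Z$ and $\pi$ are $C^\infty$-smooth in $J\times\bar\Omega$ away from the closed edges of $\Omega$, and $Z$ is real analytic in $J\times\Omega$.

{\rm c)} $T_1\in C(J,C^3(\bar\Omega))$, and $\partial_zT_1<0$ on the closed bottom plate.
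\end{proposition}

\begin{proof}
a) The triple $Z$ solves an equation of the form \eqref{1.eq} whose bilinear term obeys the inequality in \eqref{1.Best}. This inequality is all that the complex time argument of Foias and Temam requires, see \cite{FT79,CF}. Hence, $Z$ extends holomorphically, with values in the complexified $D(A)^3$, to a disc around any $t_0\in J$. The radius of the disc and the bound of the extension depend only on the stated quantities, and the Cauchy formula bounds $\Dt Z$.

Now move all terms except the Laplacians and the pressure gradients to the right-hand sides. These right-hand sides are holomorphic with values in $H^1\subset L^6$. Theorem \ref{Th.St} and the $W^{2,6}$-estimate for the Poisson equation give the H\"older regularity.

b) For holomorphic families, $\Dt$ costs no spatial regularity. So, if $Z$ is holomorphic with values in $H^k$, $k\ge2$, near an interior point or a point of an open face, then the right-hand sides are holomorphic with values in $H^{k-1}$ there. The local estimates for the Stokes and Poisson problems give $H^{k+1}$ for $Z$ and $H^k$ for the pressures, and smoothness follows by induction.

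For analyticity we use the device of Masuda \cite{Mas}. Let $Y$ consist of $Z$ and the curls of $u_1$, $u_2$ and $w$. We use the temperature equations, the vorticity equations and the identity $\Delta v=-\curl\curl v$ for solenoidal $v$. They express $\Delta Y$ as a polynomial in $Y$, $\nabla Y$ and $\Dt Y$. Moreover, $Y$ is harmonic in $(\operatorname{Re}t,\operatorname{Im}t)$. Thus, $Y$ is a smooth solution of a semilinear elliptic system in five real variables, with the Laplacian as its principal part and a polynomial nonlinearity. Such solutions are real analytic \cite{Mor}.

c) We omit the index $1$. We have $\kappa\Delta\theta=G:=\Dt\theta+(u,\nabla)T$. By a), $G\in C^\sigma(\bar\Omega)$. Since $G$ vanishes on the plates, its reflection also belongs to $C^\sigma$, and so the reflected $\theta$ belongs to $C^{2,\sigma}$. Consequently, $G\in C^{1,\sigma}(\bar\Omega)$, and its reflection is Lipschitz.

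The derivative $\partial_zG$ is reflected evenly across all faces, so it is of class $C^\sigma$ in $\R^3$. Hence $\partial_z\theta\in C^{2,\sigma}$. The derivative $\partial_xG$ vanishes on the plates, so it is of class $C^\sigma$ in the closed slab $0\le x\le L_1$. As $\partial_x\theta=0$ on the boundary of this slab, the Schauder estimate for the Dirichlet problem gives $\partial_x\theta\in C^{2,\sigma}$ there. The derivative $\partial_y\theta$ is treated in the same way. Thus $T\in C^{3,\sigma}(\bar\Omega)$, and these estimates also give continuity in $t$.

Finally, after reflection across the side walls, $1-T\ge0$ is a classical solution of a heat equation with bounded drift in the layer $0<z<1$. It equals $0$ for $z=0$ and $1$ for $z=1$. By the strong maximum principle, it is positive in the layer. The Hopf lemma then gives $\partial_zT<0$ at every point of the plane $z=0$.
\end{proof}

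\section[Preliminaries II. Temperature functionals and separation]{Preliminaries II. Temperature functionals\\ and the separation property}\label{s2}
From now on, a non-empty open set $\omega\subset\Omega$ is fixed. The resolution of a system of measurements is described by the usual approximation inequality, compare with the completeness defect in \cite{Chu} and with \cite{CJT}.

\begin{definition}\label{Def.fine}
A continuous seminorm $|\cdot|_\F$ on $C(\bar\Omega)$ is \emph{$\eb$-fine} if, for some constant $C_\F$,
\begin{equation}\label{2.fine}
\|\vartheta\|_{L^2(\omega)}\le\eb\|\vartheta\|_{H^2(\Omega)}+C_\F|\vartheta|_\F
\end{equation}
for all $\vartheta$ with $(0,\vartheta)\in D(A)$. A finite system $\F=\{F_1,\dots,F_N\}$ of continuous linear functionals on $C(\bar\Omega)$ is $\eb$-fine if the seminorm $|\vartheta|_\F:=\max_j|F_j(\vartheta)|$ is.
\end{definition}

\begin{remark}\label{Rem.ex}
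Let $F_j(\vartheta)=\vartheta(\mathtt x_j)$, where every point of $\omega$ lies within distance $h$ of one of the nodes $\mathtt x_j\in\omega$. Since $H^2(\Omega)\subset C^{1/2}(\bar\Omega)$, this system of thermometers is $Ch^{1/2}$-fine. The same holds for the averages over cells of diameter at most $h$ which cover $\omega$. The first $N$ Fourier coefficients of $\vartheta$ in $\Omega$ form an $\eb_N$-fine system with $\eb_N\to0$. The seminorm $\|\cdot\|_{L^2(\omega)}$ is $\eb$-fine for every $\eb$.

For two weak solutions, the function $|T_1(t)-T_2(t)|_\F$ is defined, continuous and bounded on the set $E(U_1)\cap E(U_2)$, which has full measure. So its time integrals below make sense.
\end{remark}

The next notion is a version of the separating functionals of \cite{IKKZ} which is local in time and includes infinitesimal perturbations.

\begin{definition}\label{Def.sep}
The temperature is \emph{separating} if, for all $J$, $U_1$, $U_2$ and $\xi=(w,\vartheta)$ as in Proposition \ref{Prop.reg}, the identity $\vartheta\equiv0$ in $J\times\Omega$ implies that $w\equiv0$ in $J\times\Omega$.
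\end{definition}

Since $\vartheta$ is analytic, separation gives the formally stronger implication
\begin{equation}\label{2.sep}
\vartheta\equiv0\ \text{ in }J\times\omega\quad\Longrightarrow\quad\xi\equiv0\ \text{ in }J\times\Omega.
\end{equation}
A standard compactness--uniqueness argument makes it quantitative.

\begin{proposition}\label{Prop.win}
Assume that the temperature is separating. Let $M,\delta>0$, and let $\tau=\tau(M)$ be as in Theorem \ref{Th.weak}. Then there is $\eb>0$ such that every $\eb$-fine seminorm admits a constant $C$ with the following property. If $U_1,U_2$ are weak solutions on $(0,\infty)$, $s\in E(U_1)\cap E(U_2)$ and $\|U_i(s)\|_V\le M$ for $i=1,2$, then $\xi=U_1-U_2$ satisfies
\begin{equation}\label{2.win}
\|\xi(s+\tau)\|\le\delta\|\xi(s)\|+C\int_s^{s+\tau}|\vartheta(t)|_\F\,dt.
\end{equation}
\end{proposition}

\begin{proof}
We shift time so that $s=0$. We multiply \eqref{1.lin} by $\xi$ and by $A\xi$, and use \eqref{1.Best}, Theorem \ref{Th.weak}\,c) and the inequality
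$$
|(B(\xi,U_1),\xi)|\le C\|U_1\|_V\|\xi\|^{1/2}\|\xi\|_V^{3/2}.
$$
On $[0,2\tau]$, with constants depending only on $M$, this gives
$$
\frac d{dt}\|\xi\|^2+\|\xi\|_V^2\le C\|\xi\|^2,\qquad
\frac d{dt}\|\xi\|_V^2\le C(1+\|AU_1\|^2)\|\xi\|_V^2.
$$
Therefore $\|\xi(t)\|^2+t\|\xi(t)\|_V^2\le C\|\xi(0)\|^2$. In particular, we may assume that $\xi(0)\ne0$. By Proposition \ref{Prop.reg}\,a), the triple $(U_1,U_2,\xi/\|\xi(0)\|)$ and its time derivative are bounded in $D(A)^3$ on every compact subset of $(0,2\tau)$, uniformly over all solutions under consideration. Thus,
\begin{equation}\label{2.sm}
\|\xi(t)\|_{H^2}\le C_1\|\xi(0)\|,\qquad t\in[\tau/2,\tau],\quad C_1=C_1(M).
\end{equation}

We claim that, for some $C_2$ independent of the solutions,
\begin{equation}\label{2.om}
\|\xi(\tau)\|\le\frac\delta2\|\xi(0)\|+C_2\int_{\tau/2}^\tau\|\vartheta\|_{L^2(\omega)}\,dt.
\end{equation}
Otherwise, there are triples $(U_1^n,U_2^n,\xi^n)$, normalized by $\|\xi^n(0)\|=1$, for which \eqref{2.om} fails with $C_2=n$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $V^3$, uniformly on compact subsets of $(0,2\tau)$. The limit $(U_1,U_2,\xi)$ is locally bounded in $D(A)^3$. It consists of two strong solutions and a solution of \eqref{1.lin}, and $\|\xi(\tau)\|\ge\delta/2$. Since $\|\xi^n(\tau)\|\le C_1$, we also have $\vartheta=0$ in $(\tau/2,\tau)\times\omega$. This contradicts \eqref{2.sep}, and \eqref{2.om} is proved.

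It remains to insert \eqref{2.fine} and \eqref{2.sm} into \eqref{2.om} and to choose $\eb$ so that $\eb C_1C_2\le\delta/2$.
\end{proof}

\section{Main result}\label{s3}
The following theorem is our form of Charney's conjecture for problem \eqref{0.B}, \eqref{0.bc}. All constants in it may depend on the parameters of the problem and on $\omega$.

\begin{theorem}\label{Th.main}
Let $\nu,\kappa,L_1,L_2>0$ and $b,f\in\R$ be arbitrary, and let $\omega\subset\Omega$ be a non-empty open set.

{\rm 1)} If two weak solutions on an open interval $J$ satisfy $T_1=T_2$ almost everywhere in $J\times\omega$, then $U_1(t)=U_2(t)$ for all $t\in J$.

{\rm 2)} For all $\rho,\eta>0$, there is $\eb>0$ such that, for every $\eb$-fine seminorm and some constant $C$,
\begin{equation}\label{3.mean}
\int_t^{t+1}\|U_1-U_2\|\,dt'\le\eta+C\int_{t-1}^{t+1}|T_1-T_2|_\F\,dt'
\end{equation}
for all $U_1,U_2\in\K_\rho$ and $t>1$. In particular, for any two weak solutions on $(0,\infty)$,
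\begin{equation}\label{3.asym}
\lim_{t\to\infty}\|T_1(t)-T_2(t)\|_{L^2(\omega)}=0\ \ \Longrightarrow\ \
\lim_{t\to\infty}\int_t^{t+1}\|U_1-U_2\|\,dt'=0.
\end{equation}

{\rm 3)} For all $\rho,M,\beta>0$, there is $\eb>0$ such that, for every $\eb$-fine seminorm and some constant $C$, the following holds. If $U_1,U_2\in\K_\rho$ and $\sup_t\|U_1(t)\|_V\le M$, then
\begin{multline}\label{3.exp}
\|U_1(t)-U_2(t)\|\le Ce^{-\beta(t-s)}\|U_1(s)-U_2(s)\|\\
+C\int_s^te^{-\beta(t-t')}|T_1(t')-T_2(t')|_\F\,dt'
\end{multline}
for almost all $s>0$ and all $t\ge s$.
\end{theorem}

Taking $\rho=\rho_0$ in the last statement and using Remark \ref{Rem.ex}, we obtain determining nodes for the temperature.

\begin{corollary}\label{Cor.nodes}
For every $M$, there is $h>0$ such that the following holds for every finite $h$-net $\{\mathtt x_j\}$ of $\omega$. Let $U_1,U_2$ be weak solutions on $(0,\infty)$ with $\|U_1(t)\|_V\le M$ for large $t$. If
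$$
\lim_{t\to\infty}\int_t^{t+1}|T_1(t',\mathtt x_j)-T_2(t',\mathtt x_j)|\,dt'=0\quad\text{for all }j,
$$
then $\|U_1(t)-U_2(t)\|\to0$ as $t\to\infty$.
\end{corollary}

In view of \S\ref{s2}, the substance of Theorem \ref{Th.main} lies in the next statement, which we prove first.

\begin{theorem}\label{Th.sep}
For all values of the parameters, the temperature is separating.
\end{theorem}

\begin{proof}
Let $U_1$, $U_2$ and $\xi=(w,0)$ be as in Definition \ref{Def.sep}, and write $T:=T_1$. By \eqref{1.linc}, the field $w$ solves the overdetermined problem
\begin{gather}
\Dt w+(u_2,\nabla)w+(w,\nabla)u_1+fe_3\times w+\nabla\pi=\nu\Delta w,\label{3.w}\\
\divv w=0,\qquad w\big|_{\partial\Omega}=0,\qquad(w,\nabla)T=0.\label{3.con}
\end{gather}
We recall that $\pi$ vanishes at the origin. We work on the side wall
$$
\Gamma:=\{y=0,\ 0<x<L_1,\ 0<z<1\}.
$$
The symbols $\nabla'$, $\divv'$ and $\Delta'$ refer to the variables $(x,z)$, and $w':=(w^x,w^z)$ is the tangential part of $w$. We set
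$$
S:=\partial_yw'\big|_\Gamma,\qquad g:=\nabla'T\big|_\Gamma,\qquad m:=\partial_y^2T\big|_\Gamma.
$$
Thus, $\nu S$ is the shear stress of $w$. By Proposition \ref{Prop.reg}, these functions are smooth in $J\times\Gamma$ and, continuously in $t$,
\begin{equation}\label{3.reg}
S\in C(\bar\Gamma),\qquad g\in C^2(\bar\Gamma),\qquad m\in C^1(\bar\Gamma),\qquad\Dt g\in C(\bar\Gamma).
\end{equation}
Our goal is to show that $S$ and $\pi$ vanish near a corner of $\Gamma$. We first derive closed equations for them.

\begin{lemma}\label{Lem.wall}
For every $t\in J$, the following identities hold on $\Gamma$:
\begin{gather}
g\cdot S=0,\qquad g\cdot\nabla'\pi=0,\label{3.alg}\\
g\cdot\nabla'\divv'S=\divv'(\mathsf P_0S)+\mathsf k_0\cdot S.\label{3.hyp}
\end{gather}
Here $\mathsf P_0:=2\nabla'g-3m\operatorname{Id}$ is a symmetric matrix of class $C^1(\bar\Gamma)$, and $\mathsf k_0:=6\nabla'm-\Delta'g-\nu^{-1}\Dt g\in C(\bar\Gamma)$.
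\end{lemma}

\begin{proof}[Proof of the lemma]
Let $S_2:=\partial_y^2w'|_\Gamma$ and $S_3:=\partial_y^3w'|_\Gamma$. The no-slip condition, incompressibility and the condition $\partial_yT|_\Gamma=0$ give the expansions
\begin{align*}
w'&=yS+\tfrac{y^2}2S_2+\tfrac{y^3}6S_3+O(y^4),& w^y&=-\tfrac{y^2}2\divv'S+O(y^3),\\
\nabla'T&=g+\tfrac{y^2}2\nabla'm+O(y^3),&\partial_yT&=ym+O(y^2).
\end{align*}
The coefficients of $y$, $y^2$ and $y^3$ in the equation $w'\cdot\nabla'T+w^y\partial_yT=0$ yield
\begin{equation}\label{3.jets}
g\cdot S=0,\qquad g\cdot S_2=0,\qquad g\cdot S_3=3m\divv'S-3S\cdot\nabla'm.
\end{equation}

We find $S_2$ and $S_3$ from \eqref{3.w}. On $\Gamma$, this equation reduces to $\nabla\pi=\nu\partial_y^2w$, that is,
\begin{equation}\label{3.pw}
\nabla'\pi=\nu S_2,\qquad\partial_y\pi=-\nu\divv'S.
\end{equation}
This proves \eqref{3.alg}.

Each of the fields $u_1$, $u_2$, $w$ has tangential part $O(y)$ and normal part $O(y^2)$, and the same is true for their tangential derivatives. Hence, the tangential parts of both convective terms in \eqref{3.w} are $O(y^2)$. So is the tangential part $(-fw^y,0)$ of the Coriolis term. We apply $\partial_y$ to the tangential part of \eqref{3.w}, put $y=0$ and use \eqref{3.pw}. This gives
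$$
S_3=\nu^{-1}\Dt S-\Delta'S-\nabla'\divv'S.
$$
The last identity in \eqref{3.jets} now becomes
\begin{equation}\label{3.pre}
g\cdot\nabla'\divv'S=\nu^{-1}g\cdot\Dt S-g\cdot\Delta'S-3\divv'(mS)+6S\cdot\nabla'm.
\end{equation}
The first two terms on the right are of lower order than they appear to be. Indeed, differentiating $g\cdot S=0$, we get
$$
g\cdot\Dt S=-\Dt g\cdot S,\qquad
g\cdot\Delta'S=-2\divv'\big((\nabla'g)S\big)+\Delta'g\cdot S.
$$
Substituting these expressions into \eqref{3.pre}, we obtain \eqref{3.hyp}.
\end{proof}

For $T=1-z$, the lemma says that $S^z=0$ and $\partial_z\partial_xS^x=0$. This is the constancy of the boundary vorticity found in \cite{IKKZ}, applied to the horizontal field $\partial_zw$, whose Stokes equation contains no pressure. For a general temperature, $\partial_x$ and $\partial_z$ are replaced by the derivatives along and across the isotherms.

We fix $t_0\in J$ for the rest of the proof.

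\begin{lemma}\label{Lem.gour}
There are an open interval $J_0\ni t_0$ and $\ell_1>0$ such that $S=0$ for $t\in J_0$ and $(x,z)\in[0,\ell_1]^2$.
\end{lemma}

\begin{proof}[Proof of the lemma]
The field $w$ belongs to $C^1(\bar\Omega)$ and vanishes on the faces $x=0$ and $z=0$. The derivative $\partial_y$ is tangential to both of these faces. Therefore,
\begin{equation}\label{3.edge}
S=0\quad\text{on the edges $x=0$ and $z=0$ of }\bar\Gamma.
\end{equation}

By Proposition \ref{Prop.reg}\,c), $g\ne0$ near the corner $(0,0)$ of $\bar\Gamma$. There we define the $C^2$ vector field $X:=-g/|g|^2$. Since $|g|^{-2}$ and $\divv'X$ are of class $C^1$, equation \eqref{3.hyp} can be written as
\begin{equation}\label{3.div}
\divv'(X\divv'S)=\divv'(\mathsf PS)+\mathsf k\cdot S,
\end{equation}
where
$$
\mathsf P=(\divv'X)\operatorname{Id}-|g|^{-2}\mathsf P_0,\qquad
\mathsf k=\mathsf P_0\nabla'|g|^{-2}-|g|^{-2}\mathsf k_0-\nabla'\divv'X.
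$$
By \eqref{3.reg}, $\mathsf P$ is of class $C^1$ and $\mathsf k$ is continuous up to the edges.

We introduce characteristic coordinates $(x,z)=\Psi(r,q)$ by solving
$$
\partial_q\Psi=X(\Psi),\qquad\Psi(r,0)=(r,0).
$$
On the edge $z=0$, we have $T=1$ and $\partial_zT<0$, so $X$ points vertically into $\Gamma$. On the edge $x=0$, we have $\partial_xT=0$, because the adjacent wall is insulated. So $X$ is tangent to this edge. Consequently, for small $\ell>0$, the map $\Psi$ is a $C^2$-diffeomorphism of $[0,\ell]^2$ onto a neighbourhood of the corner in $\bar\Gamma$. It sends the sides $r=0$ and $q=0$ into the two edges and the rest of the square into $\Gamma$. Moreover, $T(\Psi(r,q))=1-q$.

Let $j:=\det D\Psi>0$. For a $C^1$ vector field $Y$, we set $\widehat Y:=j\,(D\Psi)^{-1}(Y\circ\Psi)$, so that
$$
\divv_{r,q}\widehat Y=j\,(\divv'Y)\circ\Psi.
$$
Clearly, $\widehat X=(0,j)$. The second row of $(D\Psi)^{-1}$ is $\nabla'q=-g$, so \eqref{3.alg} gives $\widehat S=(\varphi,0)$ for a scalar function $\varphi$. This function is continuous in the closed square and of class $C^1$ inside it. By \eqref{3.edge}, it vanishes for $r=0$ and for $q=0$. Furthermore, $\partial_r\varphi=j\,(\divv'S)\circ\Psi$ is of class $C^1$ inside the square, and the transform of the field $X\divv'S$ is $(0,\partial_r\varphi)$. Thus, \eqref{3.div} turns into
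\begin{equation}\label{3.gour}
\partial_q\partial_r\varphi=\partial_r(a_1\varphi)+\partial_q(a_2\varphi)+a_0\varphi,
\end{equation}
where $a_1,a_2\in C^1([0,\ell]^2)$ and $a_0\in C([0,\ell]^2)$.

We integrate \eqref{3.gour} over $[\alpha,r]\times[\alpha,q]$ and let $\alpha\to0$. The boundary terms contain no derivatives of $\varphi$, so we obtain
$$
\varphi(r,q)=\int_0^q(a_1\varphi)(r,q')\,dq'+\int_0^r(a_2\varphi)(r',q)\,dr'
+\int_0^r\!\!\int_0^qa_0\varphi\,dq'dr'.
$$
If $|a_i|\le C$, it follows that $\max|\varphi|\le C(2\ell+\ell^2)\max|\varphi|$ on $[0,\ell]^2$. After decreasing $\ell$, we conclude that $\varphi=0$.

The norms in \eqref{3.reg} and the lower bound for $|g|$ are uniform for $t$ near $t_0$. Hence, $\ell$ can be chosen independent of such $t$, and $\Psi([0,\ell]^2)$ contains a fixed square $[0,\ell_1]^2$ with $\ell_1\le\ell$.
\end{proof}

In contrast to \cite{IKKZ}, equation \eqref{3.w} contains a pressure, which is part of the Cauchy data. The bottom edge disposes of it.

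\begin{lemma}\label{Lem.pres}
There is $\ell_2\in(0,\ell_1]$ such that $\pi(t,x,0,z)=0$ for $t\in J_0$ and $(x,z)\in[0,\ell_2]^2$.
\end{lemma}

\begin{proof}[Proof of the lemma]
We fix $t\in J_0$ and $\chi\in C_0^\infty(0,\ell_1)$, and set
$$
v(y,z):=\int\chi(x)w^x(t,x,y,z)\,dx.
$$
By \eqref{3.w}, we have $\nu(\partial_y^2+\partial_z^2)v=\Phi$, where
$$
\Phi=\int\Big[\chi\big(\Dt w^x+(u_2,\nabla)w^x+(w,\nabla)u_1^x-fw^y\big)-\nu\chi''w^x-\chi'\pi\Big]dx.
$$
By Proposition \ref{Prop.reg}\,a), $\Phi$ is of class $C^\sigma$ in the closed rectangle $[0,L_2]\times[0,1]$. The function $v$ vanishes for $y=0$ and for $z=0$. By Lemma \ref{Lem.gour}, also $\partial_yv(0,z)=0$ for $z<\ell_1$.

We extend $v$ and $\Phi$ evenly in $y$. Then $v$ is a classical solution of the Poisson equation in a small half-disc $\{y^2+z^2<\ell_3^2,\ z>0\}$. It is continuous in the closure and vanishes on the diameter, and the right-hand side is H\"older continuous in the closure. By the boundary Schauder theorem \cite[\S4.4]{GT}, $v$ is of class $C^2$ up to the diameter. Since $v(y,0)=v(0,z)=0$, both $\partial_y^2v$ and $\partial_z^2v$ vanish at the origin. Hence $\Phi(0,0)=0$.

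On the edge $y=z=0$, we have $w=\Dt w=u_2=0$. Therefore,
$$
\int\chi'(x)\pi(t,x,0,0)\,dx=0.
$$
As $\chi$ is arbitrary and $\pi$ is continuous, $\pi(t,x,0,0)$ is constant for $x\in[0,\ell_1]$. By our normalization, this constant is zero. Finally, the second identity in \eqref{3.alg} says that $\pi$ is constant along the curves $q\mapsto\Psi(r,q)$. Thus, $\pi=0$ on $\Psi([0,\ell_1]\times[0,\ell])$, and this set contains a square $[0,\ell_2]^2$ independent of $t\in J_0$.
\end{proof}

All Cauchy data of $(w,\pi)$ now vanish on a piece of the wall. We finish with the unique continuation theorem for the Stokes system with lower order terms. It was obtained from Carleman estimates by Fabre and Lebeau \cite{FL} and Fabre \cite{Fab}. The following special case is enough for us.

\begin{proposition}\label{Prop.uc}
Let $\widetilde\Omega\subset\R^3$ be a connected open set and $I$ an open interval. Let $a$ be a bounded vector field on $I\times\widetilde\Omega$, and let $c\in C(\bar I,L^\infty(\widetilde\Omega))$ be a matrix field. Assume that $(v,p)\in L^2(I,H^1(\widetilde\Omega))\times L^2(I\times\widetilde\Omega)$ solves
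$$
\Dt v-\nu\Delta v+(a,\nabla)v+cv+\nabla p=0,\qquad\divv v=0,
$$
and that $v=0$ in $I\times\mathcal O$ for a non-empty open set $\mathcal O\subset\widetilde\Omega$. Then $v=0$ in $I\times\widetilde\Omega$.
\end{proposition}

Let $\mathcal B$ be a small ball centred at $(\ell_2/2,0,\ell_2/2)$, let $\widetilde\Omega:=\Omega\cup\mathcal B$, and let $I\ni t_0$ be an open interval with compact closure in $J_0$. By Lemmas \ref{Lem.gour} and \ref{Lem.pres}, and because $\partial_yw^y|_\Gamma=0$, the functions $w$, $\nabla w$ and $\pi$ vanish on $I\times(\Gamma\cap\mathcal B)$. We extend $w$, $\pi$ and the coefficients of \eqref{3.w} by zero to $\widetilde\Omega$. The extended pair solves a system covered by Proposition \ref{Prop.uc}, and it vanishes in $I\times(\mathcal B\setminus\bar\Omega)$. Hence $w(t_0)=0$. Since $t_0\in J$ was arbitrary, Theorem \ref{Th.sep} is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th.main}]
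Throughout, $\xi=(w,\vartheta):=U_1-U_2$.

1) On each component of $E(U_1)\cap E(U_2)$, we have $\xi=0$ by Theorem \ref{Th.sep} and \eqref{2.sep}. This set is dense in $J$ and $\xi$ is weakly continuous, so $\xi=0$ on $J$.

2) We choose $M$ so that $4\rho C_\rho/M^2\le\eta/2$, and take $\tau$ and $\eb$ from Proposition \ref{Prop.win} with $\delta=\eta/(4\rho)$. By Theorem \ref{Th.weak} and the Chebyshev inequality, \eqref{2.win} applies to all $s\in(t-\tau,t+1-\tau)$ outside a set of measure at most $2C_\rho/M^2$. For these $s$,
$$
\|\xi(s+\tau)\|\le\frac\eta2+C\int_{t-1}^{t+1}|\vartheta|_\F\,dt'.
$$
For the remaining $s$, we have $\|\xi(s+\tau)\|\le2\rho$. Integration in $s$ gives \eqref{3.mean}.

Any two weak solutions on $(0,\infty)$ belong to $\K_{\rho_0}$ after a time shift. The seminorm $\|\cdot\|_{L^2(\omega)}$ is admissible in \eqref{3.mean} for every $\eta$, and \eqref{3.asym} follows.

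3) Let $K=K(M)$ be as in \eqref{1.ws}. We apply Proposition \ref{Prop.win} with $M_1:=M+(2C_\rho)^{1/2}$ in place of $M$ and with $\delta:=e^{-\beta-2K}$. Let $s\in E(U_2)$. By Theorem \ref{Th.weak}, there is $s'\in E(U_2)\cap(s,s+1/2)$ with $\|U_2(s')\|_V\le M_1$. Then $s'+\tau\in E(U_2)$ and $s'+\tau<s+1$. We use \eqref{1.ws} on $[s,s']$, estimate \eqref{2.win} on $[s',s'+\tau]$, and \eqref{1.ws} again on $[s'+\tau,s+1]$. The result is
$$
\|\xi(s+1)\|\le e^{-\beta}\|\xi(s)\|+C\int_s^{s+1}|\vartheta|_\F\,dt'.
$$
For almost every $s$, all points $s+k$, $k=0,1,\dots$, belong to $E(U_2)$, so this inequality can be iterated. Using \eqref{1.ws} on the last incomplete step, we arrive at \eqref{3.exp}.
\end{proof}

\section{Concluding remarks and open problems}\label{s4}
We close with some comments on the scope of the result, beginning with the geometry.

\begin{remark}
Some assumption on the container is necessary for the first part of Theorem \ref{Th.main}. Let $f=0$. In an upright circular cylinder, reversing the swirl of an axisymmetric solution gives another solution with the same temperature. In a horizontally periodic layer, every shear flow $u=(v(t,z),0,0)$ with $\Dt v=\nu\partial_z^2v$ and $v|_{z=0,1}=0$ is compatible with $T=1-z$. These invisible motions decay, so they do not contradict the asymptotic statement \eqref{3.asym}. Our method does not decide whether \eqref{3.asym} holds in these two 3D geometries. In the cylinder, the Goursat data on a vertical edge are missing, and in the layer there is no side wall at all.
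\end{remark}

\begin{remark}
In the language of control theory, \eqref{3.exp} is an incremental output-to-state stability estimate, see \cite{SW}. It justifies data assimilation by fitting trajectories. Suppose that the thermometers record a uniformly regular flow with errors at most $\gamma$. Then \emph{any} solution in $\K_\rho$ which reproduces the records within $\gamma$ up to time $t$ differs from the true state at time $t$ by at most $C(e^{-\beta t}+\gamma)$.

This does not conflict with the failures of nudging reported in \cite{Alt,Fos}. A nudged trajectory does not solve the temperature equation of \eqref{0.B}, so the constraint $(w,\nabla)T=0$, on which our proof rests, is lost. It would be interesting to prove convergence for a practical filter which uses this constraint. It would also be useful to bound $\eb$ in terms of the Rayleigh and Prandtl numbers. This requires a quantitative replacement for the compactness argument in Proposition \ref{Prop.win}.
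\end{remark}

\begin{remark}
The $H^1$-bound on $U_1$ in the third part of Theorem \ref{Th.main} serves to carry the estimate across the times at which a solution may be large or singular. No such bound is known for general 3D solutions. Without it, we obtain only the finite accuracy statement \eqref{3.mean} for a finite number of thermometers.

Finally, buoyancy plays no role in the proof of Theorem \ref{Th.sep}. For $b=f=0$, the result says that a Leray--Hopf solution of the 3D Navier--Stokes equations in a box is determined by a passive tracer which satisfies \eqref{0.bc} and is observed in an arbitrarily small ball. The thermal boundary conditions, by contrast, are used in an essential way. For conducting side walls, the expansion of $T$ in Lemma \ref{Lem.wall} acquires a term linear in $y$, and the equation for the shear stress becomes coupled to the wall pressure. We leave this case open.
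\end{remark}

\end{document}
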